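\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\fo}{\textsc{fo}\xspace}
\newcommand{\mso}{\textsc{mso}\xspace}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\br}{\operatorname{br}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Trees in All Classes of Unbounded Linear Cliquewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

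\begin{document}
\maketitle

\begin{abstract}
Boja\'nczyk and Ohlmann proved that a graph class of bounded cliquewidth and unbounded linear cliquewidth \fo transduces subdivisions of all binary trees. We remove the assumption on cliquewidth, which proves a conjecture of Gajarsk\'y, Pilipczuk and Toru\'nczyk. It follows that every class of unbounded linear cliquewidth \mso transduces all trees, without modulo counting. The proof also shows that a class of unbounded cliquewidth \fo transduces subdivisions of all walls or the comparability graphs of all complete binary trees. This gives the Seese Conjecture for every class that does not transduce these comparability graphs.
\end{abstract}

\section{Introduction}

Our main result is the following characterisation.

\begin{theorem}\label{thm:main}
For every class of graphs $\Cc$, the following are equivalent:
\begin{enumerate}
\item\label{it:lcw} $\Cc$ has unbounded linear cliquewidth;
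\item\label{it:fo} $\Cc$ \fo transduces a class containing a subdivision of every binary tree;
\item\label{it:mso} $\Cc$ \mso transduces the class of all trees.
\end{enumerate}
\end{theorem}

The implication from Item~\ref{it:lcw} to Item~\ref{it:fo} is Conjecture~3 of Gajarsk\'y, Pilipczuk and Toru\'nczyk~\cite{GPT}. It is a version for dense graphs of the Pathwidth Theorem~\cite{RS1}, in which transductions take the place of minors. Boja\'nczyk and Ohlmann~\cite{BO} proved it for classes of bounded cliquewidth. The proof given here applies to all classes, and does not rely on their theorem.

One consequence concerns the order on graph classes given by \mso transductions, with no modulo counting and no quantification over edges. Below, $\mathrm{Trees}_k$ is the class of trees of height at most $k$.

\begin{corollary}\label{cor:order}
In the \mso transduction order, every infinite class of graphs is either strictly above the class of trees, or equivalent to exactly one of
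\[
\mathrm{Trees}_0<\mathrm{Trees}_1<\mathrm{Trees}_2<\cdots<\mathrm{Paths}<\mathrm{Trees}.
\]
\end{corollary}

The proof also gives a result about cliquewidth. The \emph{comparability graph} of a rooted tree joins every node to all of its proper descendants.

\begin{theorem}\label{thm:walls}
Every class of graphs of unbounded cliquewidth \fo transduces
\begin{enumerate}
\item a class containing a subdivision of every wall; or
\item the class of comparability graphs of complete binary trees.
\end{enumerate}
\end{theorem}

Conjecture~4 of~\cite{GPT} says that the first alternative always holds. It would imply the Seese Conjecture~\cite{Seese}, according to which a class with a decidable \mso theory has bounded cliquewidth. We do not prove these two conjectures in full, but we obtain the following cases.

\begin{corollary}\label{cor:seese}
Both conjectures hold for every class that does not \fo transduce the comparability graphs of complete binary trees. They also hold for every class that excludes some half-graph as a semi-induced subgraph.
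\end{corollary}

\subsubsection*{Context and prior work}
If modulo counting is allowed, then Item~\ref{it:mso} of Theorem~\ref{thm:main} is known to follow from Item~\ref{it:lcw}. Indeed, Courcelle and Oum~\cite{CO} use counting to transduce all graphs from any class of unbounded cliquewidth, and~\cite{BO} covers the other classes. Recently, Choi and Oum~\cite{ChoiOum} deduced from~\cite{BO} and the grid theorem for vertex-minors that every tree is a vertex-minor of every graph of large enough linear rankwidth. The logical definition of vertex-minors uses counting as well, so this result does not give Item~\ref{it:fo} or Item~\ref{it:mso}. One level lower in the hierarchy, Ossona de Mendez, Pilipczuk and Siebertz~\cite{OPS} showed that classes of unbounded shrubdepth \fo transduce all paths.

\subsubsection*{Induced subgraphs}
For bounded cliquewidth, the result of~\cite{BO} is more precise than a transduction: it finds one of 16 tree-like patterns as induced subgraphs, up to flips. In this form it cannot be extended to all classes. There are hereditary classes of unbounded cliquewidth whose proper hereditary subclasses all have bounded linear cliquewidth~\cite{CFKLZ}. Such a class has no subclass of bounded cliquewidth and unbounded linear cliquewidth, and so it contains none of the patterns. The same examples show that Theorem~\ref{thm:main} does not reduce to~\cite{BO} by taking induced subgraphs.

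\subsubsection*{Sparse encodings}
We prove the contrapositive of Theorem~\ref{thm:main}, by defining in each graph a sparse structure from which the graph can be recovered. Encodings of this kind were constructed by Dreier, Gajarsk\'y and Pilipczuk~\cite{DGP} for transductions of classes of bounded expansion, and by Siebertz~\cite{Siebertz}, using \mso, for classes of bounded cliquewidth. Siebertz also notes that the Seese Conjecture holds for classes that have such encodings. The first construction does not allow large half-graphs, and the second one needs a bound on the width. Ours assumes only that certain graphs cannot be transduced.

\subsubsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:encoding} states the Encoding Lemma and derives from it all the results above. Section~\ref{sec:branching} introduces an induction parameter, called branching, which is zero on half-graphs and is bounded unless a tree can be transduced. Section~\ref{sec:covers} proves the Cover Lemma, which splits the rows of an adjacency matrix into parts, each inside the neighbourhood of one column, so that every column meets a bounded number of parts. Section~\ref{sec:proof} proves the Encoding Lemma. There we arrange the columns in a definable forest so that each column differs from its parent on a simpler set of rows, and apply the Cover Lemma to these differences.

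\section{Preliminaries}\label{sec:prelim}

All structures are finite, and their relations are unary or binary. When a class is under discussion, \emph{bounded} means bounded by a constant that depends only on the class.

\subsection{Transductions}

An \fo transduction makes a fixed number of copies of the input structure, with access to which elements are copies of each other. It then colours the result nondeterministically with a fixed number of unary predicates, and defines the universe and relations of the output by fixed \fo formulas. The definition for \mso is the same. A class $\Cc$ \emph{transduces} a class $\Dd$ if one transduction can output every member of $\Dd$ from some member of $\Cc$. Transductions are closed under composition. Unless \mso is mentioned, they are \fo transductions.

Suppose that for each structure in a class we have chosen a relation or a partial function, on its universe or on boundedly many copies of it. We call it \emph{definable} if one \fo formula defines it in every structure of the class, for a suitable colouring with boundedly many colours. In particular, any set of elements can be \emph{marked} by a colour.

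We need only the following standard facts about cliquewidth, see~\cite{CE}.

\begin{theorem}\label{thm:cw}
\begin{enumerate}[(a)]
\item A class of graphs of bounded cliquewidth does not \mso transduce any class of unbounded cliquewidth. The same holds for linear cliquewidth. Trees have bounded cliquewidth and unbounded linear cliquewidth.
\item Let $\Cc$ be a class of graphs that is \mso transduced from a class of structures whose Gaifman graphs have bounded treewidth (respectively, pathwidth). Then $\Cc$ has bounded cliquewidth (respectively, linear cliquewidth).
\end{enumerate}
\end{theorem}

A class of graphs is \emph{weakly sparse} if it excludes some $K_{t,t}$ as a subgraph. For such classes our theorems are known, see~\cite{GPT,BNOS}. We recall the argument.

\begin{lemma}\label{lem:sparse}
A weakly sparse class of unbounded pathwidth transduces a class containing a subdivision of every binary tree. A weakly sparse class of unbounded treewidth transduces a class containing a subdivision of every wall. No copying is needed.
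\end{lemma}

\begin{proof}
If every graph has a subdivision that is an induced subgraph of a member of the class, then we are done. Otherwise the class has bounded expansion, by a theorem of Dvo\v r\'ak~\cite{Dvorak}. Hence its graphs have proper colourings with boundedly many colours in which any two colours induce a forest of stars~\cite{NO}. We can then transduce all subgraphs, by storing in each leaf of each star whether its edge is kept. By~\cite{RS1,RS5}, the class contains all binary trees, respectively all walls, as minors. These graphs have maximum degree three, so they have subdivisions among the subgraphs.
\end{proof}

\subsection{Matrices}

A \emph{matrix} $M$ is a bipartite graph with a set $X$ of \emph{rows} and a set $Y$ of \emph{columns}. We write $E(x,y)\in\{0,1\}$ for its entries, $N(v)$ for the neighbourhood of a vertex, and $N(S)$ for the union of the neighbourhoods of the vertices in $S$. The submatrix with rows $A$ and columns $B$ is $M[A,B]$. A class of matrices is \emph{hereditary} if it is closed under submatrices. The \emph{sides} of a column $y$ are $N(y)$ and $X\setminus N(y)$, and \emph{complementing} $y$ exchanges them.

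The next statement combines the $\varepsilon$-net theorem of Haussler and Welzl~\cite{HW} with the minimax theorem.

\begin{theorem}\label{thm:nets}
For all $d$ and $\varepsilon>0$ there is $c$ such that every finite set system of VC-dimension at most $d$ has one of the following:
\begin{enumerate}[(a)]
\item a set of at most $c$ points that meets every set of the system; or
\item a probability distribution on its sets, under which every point belongs to the random set with probability less than $\varepsilon$.
\end{enumerate}
\end{theorem}

\section{Tame classes, encodings and the Encoding Lemma}\label{sec:encoding}

\begin{definition}[Tame class]
A class of structures is \emph{tame} if
\begin{enumerate}[(T1)]
\item every weakly sparse class of graphs that it transduces has bounded treewidth; and
\item it does not transduce the class of comparability graphs of complete binary trees.
\end{enumerate}
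\end{definition}

Every class transduced from a tame class is tame. For matrices, this allows us to transpose, to pass to submatrices, and to complement any set of columns.

\begin{definition}[Encoding]
An \emph{encoding} of a graph or matrix is a structure whose universe consists of the vertices and some copies of them, and which is equipped with unary predicates and partial unary functions. A class is \emph{encodable} if one can choose an encoding of each member, with a bounded number of copies, predicates and functions, so that:
\begin{enumerate}
\item the functions are definable in the original graph or matrix; and
\item one \mso formula, the \emph{decoder}, defines the original edge relation in the encoding.
\end{enumerate}
\end{definition}

\begin{lemma}[Encoding Lemma]\label{lem:encoding}
Every tame class of graphs is encodable.
\end{lemma}

Let us see how the results in the introduction follow. The Gaifman graph of an encoding with $k$ functions has an orientation of out-degree at most $k$, so it does not contain $K_{2k+1,2k+1}$. Thus an encodable class transduces the Gaifman graphs of its encodings, and these form a weakly sparse class.

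\begin{proof}[Proof of Theorem~\ref{thm:main} using Lemma~\ref{lem:encoding}]
Item~\ref{it:fo} implies Item~\ref{it:mso}, since every tree is a minor of a binary tree, and an \mso transduction can take minors of trees. Item~\ref{it:mso} implies Item~\ref{it:lcw} by Theorem~\ref{thm:cw}(a).

Suppose that Item~\ref{it:fo} fails. By Lemma~\ref{lem:sparse}, every weakly sparse class transduced from $\Cc$ has bounded pathwidth, and so (T1) holds. In the comparability graph of a complete binary tree, the ancestor relation is the inclusion order on closed neighbourhoods. These graphs therefore transduce all complete binary trees, and so (T2) holds. By the Encoding Lemma, $\Cc$ is encodable. The Gaifman graphs of the encodings have bounded pathwidth, and hence $\Cc$ has bounded linear cliquewidth by Theorem~\ref{thm:cw}(b).
\end{proof}

The transductions in~\cite{BO} do not use copying. Theorem~\ref{thm:main} holds for them too. Indeed, if subdivided binary trees are produced using $k$ copies, then identifying the copies of each vertex gives a class of bounded degree and unbounded pathwidth. This class is transduced without copying, and Lemma~\ref{lem:sparse} applies to it.

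\begin{proof}[Proof of Theorem~\ref{thm:walls} using Lemma~\ref{lem:encoding}]
If both alternatives fail, then the class is tame by Lemma~\ref{lem:sparse}, and hence encodable. The Gaifman graphs of the encodings have bounded treewidth by (T1), and so the class has bounded cliquewidth by Theorem~\ref{thm:cw}(b).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:order} and~\ref{cor:seese}]
A class of unbounded cliquewidth is strictly above the trees, by Theorems~\ref{thm:main} and~\ref{thm:cw}(a). For bounded cliquewidth, the classification in Corollary~\ref{cor:order} is proved in~\cite{BO}, building on~\cite{BC,BGP}.

Subdivided walls \mso transduce all grids, which makes the \mso theory undecidable~\cite{Seese}. So the first sentence of Corollary~\ref{cor:seese} follows from Theorem~\ref{thm:walls}. A class that excludes a semi-induced half-graph either transduces all graphs, or does not transduce the class of half-graphs~\cite{NOPRS}. In the first case both conjectures are clear. In the second case the first sentence applies, since comparability graphs of complete binary trees contain arbitrarily large semi-induced half-graphs.
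\end{proof}

It is enough to prove the Encoding Lemma for matrices. Indeed, a graph can be replaced by its adjacency matrix, whose columns are copies of the vertices, if we add to the encoding the function that maps each vertex to its copy. We will use the following closure properties.

\begin{fact}\label{fact:closure}
The union of two encodable classes is encodable. If $\Ll$ is an encodable class of matrices and $m$ is fixed, then the following classes are also encodable:
\begin{enumerate}[(a)]
\item the matrices obtained from members of $\Ll$ by complementing some columns;
\item the matrices $M$ whose rows can be partitioned into at most $m$ sets $A$ with $M[A,Y]\in\Ll$.
\end{enumerate}
\end{fact}

\begin{proof}
For the union, a predicate says which decoder to use. For (a), mark the complemented columns. For (b), mark the parts and superpose their encodings, using separate symbols and separate extra copies for each part. The decoder selects the encoding that corresponds to the given row.
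\end{proof}

\section{Preparation: branching}\label{sec:branching}

The parameter below is modelled on the Littlestone dimension, or Shelah's 2-rank, which counts nested splits of the rows by single columns. Half-graphs have arbitrarily many such splits. We count only those splits that cannot occur in a half-graph.

A \emph{tripod} is given by three sets $H_1,H_2,H_3$, each of which is a side of some column. Its \emph{cells} are the three sets $H_i\setminus(H_j\cup H_k)$ with $\{i,j,k\}=\{1,2,3\}$. A \emph{cross} is given by two columns. Its \emph{cells} are the four intersections of a side of the first column with a side of the second one.

\begin{definition}[Branching]
The \emph{branching} $\br(A)$ of a set of rows $A$ is defined as follows. The empty set has branching $-1$, and every other set has branching at least $0$. For $s\ge0$, we have $\br(A)\ge s+1$ if there is a tripod or a cross such that $\br(A\cap Z)\ge s$ for each of its cells $Z$. The branching of a matrix is the branching of its set of rows.
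\end{definition}

For example, half-graphs have branching $0$ and large matchings have branching $1$. The following properties are immediate by induction on $s$. Branching does not increase when rows or columns are removed, and it does not change when columns are complemented. For fixed $s$, the condition $\br(A)\ge s$ is expressible in \fo. If it holds, then it also holds for a subset of $A$ of size at most $4^s$.

The goal of this section is the following lemma. It is the only place where (T2) is used.

\begin{lemma}\label{lem:bounded}
Every tame class of matrices has bounded branching.
\end{lemma}

We need a standard pigeonhole principle for trees. Consider a rooted tree with all leaves at depth $n$. An \emph{embedded tree} of depth $0$ is a leaf. An embedded tree of depth $m+1$ consists of an inner node together with an embedded tree of depth $m$ in the subtree of each of its children.

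\begin{fact}\label{fact:pigeon}
Let $n\ge qm$. If the inner nodes are coloured with $q$ colours, then some embedded tree of depth $m$ has all inner nodes of the same colour. The same is true for leaves.
\end{fact}

\begin{proof}
For a node $v$, let $h_i(v)$ be the largest depth of an embedded tree of colour $i$ in the subtree of $v$, or $-1$ if there is none. The sum $\sum_i h_i$ is strictly larger at an inner node than at one of its children. This is clear if two children have different vectors $(h_i)_i$. Otherwise, the node itself can be used as a new root for one of the colours. The sum is at least $1-q$ in the leaves, so some $h_i$ is at least $m$ in the root.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
Suppose that the branching is unbounded. A transduction can add a complemented copy of each column, so we may assume that tripods use only sides of the form $N(y)$.

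We describe tripods and crosses by a set $C$ of column names, a set $D$ of cells, and a function $g\colon C\times D\to\{0,1\}$. For a tripod, $C=D=\{1,2,3\}$ and $g(c,d)=1$ exactly when $c=d$. For a cross, $C=\{1,2\}$, $D=\{0,1\}^2$ and $g(c,d)=d_c$. In both cases each $c$ cuts $D$ into two nonempty sets, according to the value of $g(c,\cdot)$, and
\begin{equation}\label{eq:nonlinear}
\text{one cannot choose one of these two sets for each $c$ so as to get an inclusion chain.}
\end{equation}
A \emph{pattern} of depth $n$ consists of rows $x_w$ for $w\in D^n$, and columns $y^c_u$ for $c\in C$ and $u\in D^{<n}$, such that
\[
E(x_w,y^c_u)=g(c,d)\qquad\text{whenever $ud$ is a prefix of $w$.}
\]
Unfolding the definition of branching gives deep trees whose inner nodes are tripods and crosses. By Fact~\ref{fact:pigeon}, for one of the two shapes the class contains patterns of every depth. Note that an embedded tree of a pattern is again a pattern.

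Two words \emph{split at $(i,j)$} if $i\ne j$ and for some $v$ they begin with $vi$ and $vj$, respectively.

\begin{claim}
There is a function $f$ such that the class contains patterns of every depth in which
\[
E(x_w,y^c_u)=f(c,i,j)\qquad\text{whenever $u$ and $w$ split at $(i,j)$.}
\]
\end{claim}

\begin{claimproof}
We first show, by induction on the desired depth, that every sufficiently deep pattern has an embedded tree with this property, except that $f$ may depend on the common prefix $v$. Let $P_i$ be the pattern below the child $i$ of the root. Treat the ordered pairs $i\ne j$ one after the other, as follows. Replace $P_i$ by an embedded tree of large but fixed depth. Colour the leaves of $P_j$ by their adjacency to all columns of $P_i$, and replace $P_j$ by a monochromatic embedded tree. Each column of $P_i$ is now constant on the rows of $P_j$. Colour each inner node of $P_i$ by the $|C|$ constant values of its columns, and replace $P_i$ by a monochromatic embedded tree. By Fact~\ref{fact:pigeon}, the trees remain as deep as we wish if the original pattern is deep enough. After all pairs have been treated, apply the induction hypothesis to each $P_i$.

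There are finitely many possible functions $f$. One more use of Fact~\ref{fact:pigeon} makes $f$ the same for all $v$, and some $f$ occurs for arbitrarily large depths.
\end{claimproof}

From such patterns we will transduce the comparability graphs of all complete binary trees, contradicting (T2).

\paragraph{Case 1: $f(c,i,j)=f(c,j,i)$ for some $c$ and $i\ne j$.}
Call this value $\gamma$, and choose $k\in D$ with $g(c,k)\ne\gamma$. For a word $s=s_1\cdots s_p$ over $\{i,j\}$, let $\hat s=ks_1ks_2\cdots ks_p$. In a pattern of depth $2h+1$, mark the rows $x_{\hat sk}$ with $|s|=h$ and the columns $y^c_{\hat t}$ with $|t|\le h$. The entry for $s$ and $t$ differs from $\gamma$ exactly when $t$ is a prefix of $s$. Hence two words $t,t'$ are comparable in the prefix order exactly when some marked row has an entry other than $\gamma$ in both of their columns. This defines the comparability graph.

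\medskip
From now on we assume that Case~1 does not hold. Write $i<_c j$ if $f(c,j,i)=1$. Each $<_c$ is then a tournament on $D$. For words that split at $(i,j)$, write $w<_c u$ if $i<_c j$. For such words, $x_w$ is adjacent to $y^c_u$ exactly when $w<_c u$.

Call a set $L\subseteq D^{n-1}$ \emph{binary} if every word has at most two one-letter extensions that are prefixes of words in $L$. On a binary set, $<_c$ is a linear order. Fix $d_0\in D$, and identify each $w\in L$ with the row $x_{wd_0}$. This order is definable. Indeed, mark the rows of $L$ and the columns $y^c_w$ for $w\in L$. The marked neighbours of $y^c_w$ are the rows before $w$, together with $w$ itself if $g(c,d_0)=1$. So $w<_c w'$ holds exactly when some marked column is adjacent to $w$ and not to $w'$.

\paragraph{Case 2: $g(c,i)=1$, $g(c,j)=0$ and $j<_c i$ for some $c,i,j$.}
This case resembles the broken half-graphs of~\cite{BO}. Let $L=\{i,j\}^{n-1}$ and let $u\in\{i,j\}^{<n-1}$. Read the rows of $L$ in the order $<_c$. The column $y^c_u$ has value $1$ before the rows that extend $u$, then $0$ on the rows that extend $uj$, then $1$ on the rows that extend $ui$, and $0$ afterwards. So a row extends $u$ exactly when it lies in an interval that starts with a non-neighbour of $y^c_u$ and ends with a neighbour. This is definable, and two words $u,u'$ are comparable exactly when some row extends both.

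\paragraph{Case 3: $g(c,i)=1$ and $g(c,j)=0$ always imply $i<_c j$.}
Suppose first that each $<_c$ is equal or opposite to a single tournament $<$. Then for each $c$, one of the two sets into which $c$ cuts $D$ has all of its elements before all elements of the other one, with respect to $<$. Any two sets with this property are nested, contradicting~\eqref{eq:nonlinear}.

Therefore some $<_c$ and $<_{c'}$ agree on a pair $\{i,j\}$ and disagree on a pair $\{k,l\}$. For a word $s=s_1\cdots s_p$ over $\{i,j\}$ with $p\le h$, let $w_s$ be the word $ls_1ls_2\cdots ls_pk$, padded with a fixed letter to length $2h+1$. These words form a binary set, in a pattern of depth $2h+2$. If $s$ is a proper prefix of $t$, then $w_s$ and $w_t$ split at $(k,l)$. If $s$ and $t$ are incomparable, then they split at $(i,j)$ or $(j,i)$. Hence the definable orders $<_c$ and $<_{c'}$ disagree exactly on the comparable pairs.
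\end{proof}

\section{The Cover Lemma}\label{sec:covers}

\begin{definition}[Cover]
A \emph{cover} of a matrix is a function $f$ that assigns to every non-isolated row one of its neighbours. Its \emph{load} is the maximum of $|f(N(y))|$ over all columns $y$. We write $\kappa(M)$ for the least $k$ such that every submatrix of $M$ has a cover of load at most $k$.
\end{definition}

This section proves the following statement.

\begin{lemma}[Cover Lemma]\label{lem:cover}
The parameter $\kappa$ is bounded on every tame class of matrices.
\end{lemma}

\subsection{Definability and unions}

The first lemma is the usual colouring argument for guidance systems, see~\cite{BP}.

\begin{lemma}\label{lem:definable}
Covers of bounded load are definable.
\end{lemma}

\begin{proof}
Let $f$ have load at most $k$. Draw an arc from each column $y$ to every other column in $f(N(y))$. The out-degree is at most $k$, so this digraph has a proper colouring with $2k+1$ colours. Give each non-isolated row $x$ the colour of $f(x)$. Every other neighbour of $x$ has an arc to $f(x)$. Hence $f(x)$ is the only neighbour of $x$ that has the same colour as $x$.
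\end{proof}

When the matrix is clear, we write $\kappa(A,B)$ for $\kappa(M[A,B])$. By definition, $\kappa$ does not increase in submatrices. It is the maximum of its values on the connected components, and
\begin{equation}\label{eq:rows}
\kappa(A_1\cup A_2,B)\le\kappa(A_1,B)+\kappa(A_2,B).
\end{equation}
For unions of columns we need tameness.

\begin{lemma}\label{lem:columns}
For every tame class of matrices and every $k$ there is $k'$ such that $\kappa(A,B_1)\le k$ and $\kappa(A,B_2)\le k$ imply $\kappa(A,B_1\cup B_2)\le k'$.
\end{lemma}

\begin{proof}
We may assume that $B_1$ and $B_2$ are disjoint. The assumption is inherited by submatrices, so it suffices to find one cover of $M[A,B_1\cup B_2]$ with bounded load. Let $f_i$ be a cover of $M[A,B_i]$ of load at most $k$. Let $Q$ be the graph on $B_1\cup B_2$ with an edge $f_1(x)f_2(x)$ for each row $x$ where both functions are defined.

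By Lemma~\ref{lem:definable}, marking one row for each edge lets us transduce the $1$-subdivision of $Q$. This graph contains no $K_{2,2}$, so it has bounded treewidth by (T1). Hence $Q$ has an orientation whose out-degree is at most some constant $d$.

Let $f(x)$ be the head of the edge $f_1(x)f_2(x)$, or the only defined value among $f_1(x),f_2(x)$ if there is just one. For $y\in B_i$, every element of $f(N(y))$ belongs to $f_i(N(y))$ or is an out-neighbour of an element of that set. So $f$ has load at most $k(d+1)$.
\end{proof}

\subsection{From neighbourhoods to the whole matrix}

The next lemma is the main step. Its proof combines the repeated layering of Klein, Plotkin and Rao~\cite{KPR} with a case distinction on the size of balls, as in Scott's work on induced trees~\cite{Scott}.

\begin{lemma}\label{lem:local}
Let $\Mm$ be a tame class of matrices in which $\kappa(N(y),Y)$ and $\kappa(X,N(x))$ are bounded, over all columns $y$ and rows $x$. Then $\kappa$ is bounded on $\Mm$.
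\end{lemma}

We will use a simple Ramsey argument, of the kind that produces the crossing patterns in~\cite{DMT}.

\begin{fact}\label{fact:triangular}
For every $t$ there is $T$ with the following property. Let $R$ be a binary relation, and let $q_{ij}$ and $z_j$, for $1\le i,j\le T$, be elements such that $R(q_{ij},z_j)$ holds and $R(q_{ij},z_{j'})$ fails for all $j'>j$. Then there are sets $I,J$ of size $t$ such that the map $q_{ij}\mapsto z_j$, for $i\in I$ and $j\in J$, is definable from $R$ by a formula that does not depend on $t$.
\end{fact}

\begin{proof}
By Ramsey's theorem, we can choose $I$ and $J$ so that the truth value of $R(q_{ij},z_{j'})$ is the same for all $i\in I$ and all $j'<j$ in $J$. Mark the remaining elements $q_{ij}$ and $z_j$. For a marked $q$, let $Z(q)$ be the set of marked $z$ with $R(q,z)$. Either $Z(q_{ij})=\{z_j\}$ for all $i,j$, or $Z(q_{ij})=\{z_{j'}:j'\in J,\ j'\le j\}$ for all $i,j$. In both cases, $z_j$ is the only element of $Z(q_{ij})$ that belongs to no set $Z(q)$ strictly contained in $Z(q_{ij})$.
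\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Suppose that there are matrices $M_n\in\Mm$ with $\kappa(M_n)\ge n$. To avoid a long list of constants, we fix a non-principal ultrafilter on $\mathbb N$ and work with sequences. In this proof, a \emph{vertex} is a sequence that picks a vertex in each $M_n$, and a \emph{set} is a sequence that picks a set of vertices in each $M_n$. Operations are performed coordinatewise, and a statement holds if the indices $n$ where it is true form a set in the ultrafilter. Any finite configuration that we construct therefore exists in some $M_n$.

A set $U$ is \emph{large} if for every $k\in\mathbb N$ the submatrix induced by $U$ has $\kappa\ge k$. The set of all vertices is large. A large set contains both rows and columns, and it has a large connected component. By~\eqref{eq:rows} and Lemma~\ref{lem:columns}:
\begin{enumerate}[$(*)$]
\item if the rows of a large set are split into finitely many parts, then one of the parts, together with all columns of the set, is large; and likewise for columns.
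\end{enumerate}
Call a set $S$ \emph{negligible in $U$} if neither of the following is large: the rows of $S\cap U$ together with all columns of $U$, and the columns of $S\cap U$ together with all rows of $U$. Such a set is also negligible in every subset of $U$. By $(*)$, removing finitely many negligible sets from a large set leaves a large set. Single vertices are always negligible, and so are neighbourhoods, by the assumption of the lemma.

Write $N^2_U(v)$ for the set of vertices in $U$ that have a common neighbour with $v$ in $U$. There are two cases. In each of them we contradict (T1). Below, $t$ is arbitrary and $T$ is sufficiently large in terms of $t$.

\paragraph{Case 1: every large set $U$ has a vertex $v$ such that $N^2_U(v)$ is not negligible in $U$.}
We construct large sets $U_1\supseteq U_2\supseteq\cdots$ and vertices $v_i\in U_i$. Given $U_i$, choose $v_i$ as in the assumption of this case. If $v_i$ is a row, then the rows in $N^2_{U_i}(v_i)$ together with the columns of $U_i$ form a large set. Remove $v_i$ and $N(v_i)$ from it, and call the result $U_{i+1}$. If $v_i$ is a column, proceed symmetrically.

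After $2T$ steps, at least $T$ of the vertices $v_i$ are of the same kind. The rest of the argument is symmetric in rows and columns, so assume that they are rows. Keep only $T$ such steps, renumber them $1,\ldots,T$, and let $U$ be the last set constructed. Every row of $U$ has a common neighbour with $v_i$ in $U_i$, for each $i$.

For $j=1,\ldots,T$ in turn, choose a row $z_j\in U$ outside the negligible sets $N(q_{ij'})$ with $j'<j$, and then for each $i$ choose a common neighbour $q_{ij}\in U_i$ of $v_i$ and $z_j$. The vertex $q_{ij}$ is
\begin{itemize}
\item adjacent to $z_j$, and not adjacent to $z_{j'}$ for $j'>j$;
\item adjacent to $v_i$, and not adjacent to $v_{i'}$ for $i'<i$, because $U_i$ avoids $N(v_{i'})$.
\end{itemize}
In particular, all the chosen vertices are distinct. Apply Fact~\ref{fact:triangular} twice, the second time with the indices exchanged and their order reversed. We obtain $t$ values of $i$ and $t$ values of $j$ for which both $q_{ij}\mapsto z_j$ and $q_{ij}\mapsto v_i$ are definable. Hence $\Mm$ transduces the $1$-subdivision of $K_{t,t}$ for all $t$, contradicting (T1).

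\paragraph{Case 2: there is a large set $U_1$ in which $N^2_{U_1}(v)$ is negligible for all $v\in U_1$.}
Again we construct large sets $U_1\supseteq U_2\supseteq\cdots$. Given $U_i$, choose a large connected component of it and a vertex $r_i$ in this component. Let $L^i_\ell$ be the set of vertices at distance $\ell$ from $r_i$ in the component. Group these layers according to $\ell$ modulo $4$. By $(*)$, one group of rows together with one group of columns is large. This set has a large connected component, which lies within two consecutive layers. So for some $\ell_i$, which may depend on $n$, the set
\[
U_{i+1}=L^i_{\ell_i}\cup L^i_{\ell_i+1}
\]
is large. The layers $L^i_0,L^i_1,L^i_2$ are negligible, and hence $\ell_i\ge3$. Let $C_i$ be the union of the layers $L^i_\ell$ with $\ell\le\ell_i-2$. This set is disjoint from $U_{i+1}$ and has no edges to it. Therefore the sets $C_i$ are pairwise disjoint, with no edges between them.

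As before, we perform $2T$ steps and keep $T$ of them in which $L^i_{\ell_i}$ consists, say, of rows. Let $U$ be the last set constructed. For $j=1,\ldots,T$ in turn, choose a row $z_j\in U$ outside the negligible sets $N^2_{U_1}(q_{ij'})$ with $j'<j$. This row belongs to $L^i_{\ell_i}$ for each $i$, so we can choose $q_{ij}\in L^i_{\ell_i-2}$ that has a common neighbour with $z_j$ in $U_1$. Apply Fact~\ref{fact:triangular} to the definable relation of having a common neighbour in $U_1$. We obtain sets $I,J$ of size $t$ on which $q_{ij}\mapsto z_j$ is definable.

Let $H$ be a wall with at most $t$ vertices. It is bipartite, so we can view its edges as pairs in $I\times J$. For each edge $(i,j)$, mark a path in $C_i$ from $q_{ij}$ to $r_i$ that has one vertex in each layer. Output the subgraph induced by all marked vertices, and add the vertices $z_j$ and the edges $q_{ij}z_j$ for the edges $(i,j)$ of $H$. Since $H$ has maximum degree three, each layer contains at most three marked vertices, and so the output has maximum degree at most $7$. Contracting the marked part of each $C_i$ shows that $H$ is a minor of the output. Hence $\Mm$ transduces a class of bounded degree and unbounded treewidth, contradicting (T1).
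\end{proof}

\subsection{Making the neighbourhoods simpler}

To apply Lemma~\ref{lem:local} inductively, we need neighbourhoods to have smaller branching than the whole matrix. This can be arranged by removing the neighbours of a few columns. We write $\br^*$ for the branching in the transposed matrix, which applies to sets of columns.

\begin{lemma}\label{lem:remove}
For every tame class of matrices and all $s,t\ge0$ there is $c$ with the following property. Every matrix in the class with $\br(X)\le s$ and $\br^*(Y)\le t$ has a set $S$ of at most $c$ columns such that
\begin{enumerate}[(a)]
\item $\br(N(y)\setminus N(S))<s$ for every column $y$; and
\item $\br^*(N(x))<t$ for every row $x\notin N(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions are preserved when $S$ grows, so we treat them separately. The neighbourhoods of rows have bounded VC-dimension, since a shattered set of $m$ columns gives the $1$-subdivision of $K_m$ as a submatrix, which is excluded for large $m$ by (T1). By the Sauer--Shelah lemma, unions of at most $4^s$ such neighbourhoods also have bounded VC-dimension.

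For (a), call a set $W$ of at most $4^s$ rows a \emph{witness} if $\br(W)\ge s$ and $W\subseteq N(y_W)$ for some column $y_W$. Apply Theorem~\ref{thm:nets}, with $\varepsilon=1/6$, to the sets $N(W)$ where $W$ is a witness. If a set $S$ meets all of them, then no witness avoids $N(S)$, and so (a) holds. Otherwise, draw three witnesses $W_1,W_2,W_3$ independently from the distribution given by the theorem. Each of the six events $y_{W_i}\in N(W_j)$, for $i\ne j$, has probability less than $1/6$. So for some outcome none of them occurs. The sets $N(y_{W_i})$ then form a tripod with a witness in each cell, contradicting $\br(X)\le s$.

For (b), consider the rows $x$ with $\br^*(N(x))\ge t$. For each of them, fix a set $W_x\subseteq N(x)$ of at most $4^t$ columns with $\br^*(W_x)\ge t$. Apply Theorem~\ref{thm:nets}, with $\varepsilon=1/(6\cdot4^t)$, to the neighbourhoods of these rows. If a set $S$ meets all of them, then (b) holds. Otherwise, draw three such rows $x_1,x_2,x_3$ independently. For $i\ne j$, the set $N(x_j)$ meets $W_{x_i}$ with probability less than $1/6$. As before, some outcome gives a tripod in the transposed matrix with a set $W_{x_i}$ in each cell, contradicting $\br^*(Y)\le t$.
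\end{proof}

\begin{proof}[Proof of the Cover Lemma]
We may assume that the class $\Mm$ is hereditary. Let $\Mm_{s,t}$ be the hereditary subclass given by $\br(X)\le s$ and $\br^*(Y)\le t$. By Lemma~\ref{lem:bounded}, applied to $\Mm$ and to its transpose, $\Mm=\Mm_{s,t}$ for some $s$ and $t$. We show that $\kappa$ is bounded on $\Mm_{s,t}$ by induction on $s+t$. If $s$ or $t$ is $-1$, then the matrices have no edges.

Otherwise, for $M\in\Mm_{s,t}$ take $S$ from Lemma~\ref{lem:remove}, and let $M'$ be obtained by removing the rows in $N(S)$. In $M'$, restricting the rows to the neighbourhood of a column gives a member of $\Mm_{s-1,t}$. Restricting the columns to the neighbourhood of a row gives a member of $\Mm_{s,t-1}$. By the induction hypothesis and Lemma~\ref{lem:local}, $\kappa(M')$ is bounded. Extend a cover of $M'$ to $M$ by sending each removed row to a neighbour in $S$. This increases the load by at most $|S|$. Thus every matrix in $\Mm_{s,t}$ has a cover of bounded load, which suffices because this class is hereditary.
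\end{proof}

\begin{corollary}[Definable choice]\label{cor:choice}
In a tame class of structures, every definable binary relation contains a definable partial function with the same domain.
\end{corollary}

\begin{proof}
View the relation as a matrix on two copies of the universe. These matrices form a tame class. Apply the Cover Lemma and Lemma~\ref{lem:definable}.
\end{proof}

\section{Proof of the Encoding Lemma}\label{sec:proof}

\subsection{Differences of columns}

Storing a vector as its difference with a similar vector, along a spanning forest, is a standard compression technique. The following lemma shows that it can be carried out definably. The differences may be large sets, provided that we already know how to encode them.

\begin{lemma}\label{lem:differences}
Let $\Mm$ be a tame class of matrices, and let $\Ll$ be a hereditary encodable class. Call a set $A$ of rows of $M$ \emph{easy} if $M[A,Y]\in\Ll$. Suppose that on the columns of each $M\in\Mm$ there is a definable graph $\Gamma$ such that:
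\begin{enumerate}
\item $N(y)\sd N(z)$ is easy for every edge $yz$ of $\Gamma$; and
\item every connected component of $\Gamma$ contains a column $y$ such that $N(y)$ is easy.
\end{enumerate}
Then $\Mm$ is encodable.
\end{lemma}

\begin{proof}
Mark the columns with an easy neighbourhood, and call them \emph{roots}. Colour each column by its distance in $\Gamma$ to the set of roots, modulo $3$. This defines the relation between a column and those of its neighbours in $\Gamma$ that are one step closer to the roots. By Corollary~\ref{cor:choice}, there is a definable function $\pi$ that picks one such neighbour for every non-root. Put
\[
\Delta(y)=\begin{cases}N(y)&\text{if $y$ is a root,}\\ N(y)\sd N(\pi(y))&\text{otherwise.}\end{cases}
\]
All these sets are easy. A row belongs to $N(y)$ exactly when it belongs to $\Delta(z)$ for an odd number of columns $z$ on the path $y,\pi(y),\pi^2(y),\ldots$ that leads to a root. Since this path is linearly ordered, the parity can be expressed in \mso. So we put $\pi$ into the encoding, and it remains to encode the relation $x\in\Delta(y)$.

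This relation is definable, so the corresponding matrices form a tame class. By the Cover Lemma and Lemma~\ref{lem:definable}, there are a constant $k$ and a definable function $f$, from the union of the sets $\Delta(y)$ to the columns, such that
\[
x\in\Delta(f(x))\qquad\text{and}\qquad|f(\Delta(y))|\le k.
\]
Using Corollary~\ref{cor:choice} $k$ times, we get definable partial functions $g_1,\ldots,g_k$ such that $g_1(y),\ldots,g_k(y)$ list the elements of $f(\Delta(y))$. For a column $z$, let
\[
A_z=f^{-1}(z),\qquad B_z=\{y,\pi(y):y\in Y,\ z\in f(\Delta(y))\},
\]
where $\pi(y)$ is omitted if $y$ is a root. As $A_z\subseteq\Delta(z)$, the matrix $M[A_z,B_z]$ belongs to $\Ll$.

The sets $A_z$ are disjoint, but a column may belong to many sets $B_z$. We separate these occurrences as follows. For every $y$ and $i$ such that $g_i(y)$ is defined, create a copy $(y,i,0)$ of $y$ that \emph{names} the pair $(g_i(y),y)$. If $y$ is not a root, create also a copy $(y,i,1)$ that names the pair $(g_i(y),\pi(y))$. The named pairs are exactly the pairs $(z,b)$ with $b\in B_z$. Mark one copy for each named pair, and let $r$ be the definable function that sends each copy to the marked copy naming the same pair. Let $M_z$ be the matrix $M[A_z,B_z]$, with each column $b$ represented by the marked copy that names $(z,b)$.

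The matrices $M_z$ are pairwise disjoint. Their edges are definable, and so is the function that sends each vertex of $M_z$ to $z$. We can therefore define the encodings of all $M_z$ at once, by relativising the formulas for $\Ll$ to the elements with a given value of $z$. To the union of these encodings we add the function that sends each element of the encoding of $M_z$ to $z$. It allows the decoder for $\Ll$ to be relativised in the same way. Finally, we add $f$, $g_1,\ldots,g_k$, $r$ and the functions $y\mapsto(y,i,0)$ and $y\mapsto(y,i,1)$.

Now $x\in\Delta(y)$ holds exactly when there is $i$ such that $f(x)=g_i(y)$ and, in $M_{f(x)}$, the row $x$ is adjacent to exactly one of $r(y,i,0)$ and $r(y,i,1)$. For a root $y$, only the first of these is considered. This is an \mso condition on the encoding.
\end{proof}

\subsection{Ordering the columns}

It remains to find the graph $\Gamma$. The idea is that, in the absence of tripods and crosses, the columns are linearly ordered by inclusion up to sets of smaller branching. Consecutive columns in this order have an easy difference.

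\begin{proof}[Proof of the Encoding Lemma]
Let $\Mm$ be a tame class of matrices. We may assume that it is hereditary and closed under complementing columns. By Lemma~\ref{lem:bounded}, it suffices to show by induction on $s$ that the matrices in $\Mm$ of branching at most $s$ form an encodable class. For $s=-1$ there are no rows, so let $s\ge0$.

Let $\Ll_1$ consist of the matrices in $\Mm$ whose rows can be partitioned into at most $8$ sets of branching less than $s$. This class is hereditary, and it is encodable by the induction hypothesis and Fact~\ref{fact:closure}(b). Let $\Ll_2$ consist of the matrices $M\in\Mm$ in which every column has a side $A$ with $M[A,Y]\in\Ll_1$. This class is also hereditary. It is encodable: complement the columns so that these sides become neighbourhoods, apply Lemma~\ref{lem:differences} to $\Ll_1$ and the edgeless graph $\Gamma$, and use Fact~\ref{fact:closure}(a).

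Consider now a matrix $M\in\Mm$ of branching at most $s$. We say that a set $A$ of rows is
\begin{itemize}
\item \emph{heavy}, if $\br(A)\ge s$;
\item \emph{$m$-light}, if there are at most $m$ columns such that, when $A$ is partitioned according to adjacency to these columns, no part is heavy;
\item \emph{thin}, if every column has a side whose intersection with $A$ is $3$-light.
\end{itemize}
These properties are expressible in \fo, depend only on $M[A,Y]$, and are not affected by complementing columns. Being non-heavy or $m$-light is inherited by subsets. If $A$ is thin, then $M[A,Y]\in\Ll_2$. Since $\br(X)\le s$, no tripod or cross has all of its cells heavy.

If $X$ is thin, then $M\in\Ll_2$ and there is nothing to do. Otherwise, some column has sides $X_0$ and $X_1$ neither of which is $3$-light. By Fact~\ref{fact:closure}, it is enough to encode the matrices $M[X_0,Y]$ and $M[X_1,Y]$ that arise in this way, and we may first complement any of their columns. By symmetry, we consider $M[X_0,Y]$.

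Write $[y]$ for $N(y)\cap X_0$. Call a column \emph{active} if both of its sides have a heavy intersection with $X_0$. We complement columns as follows. If $y$ is not active, we ensure that $[y]$ is not heavy. If $y$ is active, then one of its sides has a non-heavy intersection with $X_1$, since otherwise we would have a cross with four heavy cells. We ensure that this side is $N(y)$.

For active columns $y$ and $z$, write $y\preceq z$ if $[y]\setminus[z]$ is not heavy.

\begin{claim}\label{claim:total}
For all active columns $y$ and $z$, we have $y\preceq z$ or $z\preceq y$.
\end{claim}

\begin{claimproof}
The sets $X_1\cap N(y)$ and $X_1\cap N(z)$ are not heavy. As $X_1$ is not $2$-light, the set $X_1\setminus(N(y)\cup N(z))$ must be heavy. It is a cell of the tripod $N(y),N(z),X_1$, whose other cells are $[y]\setminus[z]$ and $[z]\setminus[y]$. So one of these two is not heavy.
\end{claimproof}

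The relation $\preceq$ need not be transitive, so we use a stronger relation to sort the columns. Write $y\ll z$ if $[z]\setminus[y]$ is not $1$-light. The \emph{score} of an active column $y$ is the number of active columns $w$ with $w\preceq y$.

\begin{claim}\label{claim:score}
If $y$ and $z$ are active and $y\ll z$, then $y$ has a strictly smaller score than $z$.
\end{claim}

\begin{claimproof}
Let $w\preceq y$. The column $w$ cuts $[z]\setminus[y]$ into a subset of $[w]\setminus[y]$ and a subset of $[z]\setminus[w]$. The first one is not heavy, so the second one is. Hence $z\not\preceq w$, and Claim~\ref{claim:total} gives $w\preceq z$. Thus every column counted for $y$ is counted for $z$. Moreover $z\preceq z$, while $z\not\preceq y$ because $[z]\setminus[y]$ is heavy.
\end{claimproof}

List the active columns as $y_1,\ldots,y_n$ in non-decreasing order of score.

\begin{claim}\label{claim:thin}
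The set $[y_1]$ and all the sets $[y_i]\sd[y_{i+1}]$ are thin.
\end{claim}

\begin{claimproof}
Let $w$ be any column. We find a suitable side of $w$ for each of these sets.

Consider first $[y_1]$. If $w$ is not active, then $[y_1]\cap[w]$ is not heavy. If $w$ is active, then $w\ll y_1$ fails by Claim~\ref{claim:score}, and so $[y_1]\setminus[w]$ is $1$-light.

Now let $y=y_i$ and $z=y_{i+1}$. By Claim~\ref{claim:score}, $z\ll y$ fails, and so $[y]\setminus[z]$ is $1$-light. We show that some side of $w$ has a $1$-light intersection with $[z]\setminus[y]$. If $w$ is not active, take the side $N(w)$. If $w$ is active, then its score is not strictly between those of $y$ and $z$, so one of $y\ll w$ and $w\ll z$ fails. In the first case $[w]\setminus[y]$ is $1$-light, and we take the side $N(w)$. In the second case $[z]\setminus[w]$ is $1$-light, and we take the other side.

The intersection of the chosen side with $[y]\sd[z]$ is the union of two $1$-light sets, which are separated by the column $y$. Therefore it is $3$-light.
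\end{claimproof}

Let $\Gamma$ join two columns $y$ and $z$ when $[y]\sd[z]$ is thin. This graph is definable in $M[X_0,Y]$. By Claim~\ref{claim:thin}, all active columns are in the connected component of $y_1$, and $[y_1]$ is thin. If $y$ is not active, then $[y]$ is not heavy, and hence it is thin. So Lemma~\ref{lem:differences} applies to the matrices $M[X_0,Y]$ with $\Ll=\Ll_2$. This completes the induction.
\end{proof}

\section{Conclusions}

Subdivided binary trees are the only obstruction to bounded linear cliquewidth under \fo transductions, in every class of graphs. For \mso without counting, the only part of the transduction order that remains unknown is the one strictly above the trees.

The Seese Conjecture, and the stronger Conjecture~4 of~\cite{GPT}, remain open. By Theorem~\ref{thm:walls}, a counterexample to either of them must transduce the comparability graphs of all complete binary trees. To settle Conjecture~4 along our lines, one would have to prove the Encoding Lemma from (T1) alone. For the Seese Conjecture, it would suffice to do this with \mso in place of \fo throughout.

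A new idea is needed for this, because the Cover Lemma fails without (T2). Take as rows the nodes of a complete binary tree of depth $n$, and as columns its root-to-leaf paths. These matrices have bounded cliquewidth, so they satisfy (T1). Given a cover, walk down from the root, always moving to the child that is not on the path assigned to the current node. The resulting path witnesses a load of $n+1$.

\end{document}
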